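\documentclass[english]{article}
\usepackage{amsmath,amsthm,amssymb,url}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\uU{{\underline U}}
\newcommand\RR{\mathbb{R}}
\newcommand\NN{\mathbb{N}}
\newcommand\bA{\mathbb{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cI{\mathcal{I}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\dd{\,\mathrm{d}}
\renewcommand\d{\partial}
\newcommand\I{\mathrm{I}}
\newcommand\II{\mathrm{II}}
\newcommand\tw{\widetilde w}
\newcommand\ta{\widetilde\alpha}
\DeclareMathOperator{\diag}{diag}

\title{Large-time asymptotic stability of fronts\\ of hyperbolic systems of balance laws\\ under discontinuous perturbations}
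\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that spectrally stable non-characteristic fronts of strictly hyperbolic systems of balance laws, with genuinely nonlinear or linearly degenerate fields, are asymptotically orbitally stable under small perturbations of bounded variation. The fronts have arbitrary amplitude and may be smooth or contain a shock. For relaxation systems, perturbations in $L^1\cap BV$ generate global solutions that converge at the rates of the heat equation. In the presence of a spectral gap no localization is needed, and convergence is exponential at any rate below the gap.
\end{abstract}

\section*{Introduction}

We study the large-time behavior of solutions to systems of balance laws
\begin{equation}\label{eq}
\d_tU+\d_x\big(f(U)\big)=g(U),\qquad U:\RR_+\times\RR\to\RR^n,
\end{equation}
near a traveling front, that is, near a wave $\uU(x-\sigma t)$ whose profile joins two zeros of $g$. The profile may be smooth or contain one shock, and its amplitude is arbitrary.

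Two situations occur in applications. When the zeros of $g$ are isolated and stable, one expects exponential convergence. The simplest fronts are then Riemann shocks, whose profiles are piecewise constant. When \eqref{eq} is a relaxation system, some components of $g$ vanish identically and the zeros of $g$ form a manifold. There is then no spectral gap and one expects diffusive rates. Hydraulic jumps in an inclined channel are of this kind. In both situations the basic question is whether spectral stability implies nonlinear stability.

For scalar equations this was settled by Duch\^ene and Rodrigues, for Riemann shocks in \cite{DR1} and for more general waves in \cite{DR2}. In \cite{DR1} perturbations may carry discontinuities of their own. The proof evolves the smooth pieces of the solution separately and glues them back, which is specific to a single equation, and that paper ends by leaving open the case of discontinuous perturbations of systems. For systems such perturbations are hard to avoid. A small smooth perturbation of the two sides of a shock generically violates the Rankine--Hugoniot conditions and emits $n-1$ waves, and a small perturbation with a steep gradient may break. The natural framework is that of functions of bounded variation.

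So far the stability theory for general systems has developed in two separate directions. The first deals with large waves and regular perturbations. After the work of Liu on weak profiles \cite{Liu}, Mascia and Zumbrun \cite{MZ1,MZ2} showed that spectral stability implies nonlinear stability for smooth relaxation profiles. Yang and Zumbrun \cite{YZ} treated the discontinuous profiles of the Saint-Venant equations, and Faye and Rodrigues \cite{FR} the Riemann shocks of general systems with a spectral gap. These results require smallness in a Sobolev space embedded in the Lipschitz functions and, at a shock, compatibility conditions. The smallness is used in a \emph{damping estimate}, which slaves high derivatives to low ones; see \cite{Z,RZ,Ba} for recent versions. The second direction deals with $BV$ solutions near \emph{constant} states, under diagonal dominance \cite{DH,AG} or under the weaker dissipation conditions of Dafermos \cite{Da1,Da2}. Rough perturbations of nontrivial waves have also been handled for models with a comparison principle, as in \cite{MN}.

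Here we join these two directions. Under the usual spectral assumptions on the front, every perturbation that is small in $L^1\cap BV$ generates a global solution, which converges to the family of translates of the front at rate $t^{-\frac12(1-\frac1p)}$ in $L^p$ (Theorem~\ref{Th.relax}). With a spectral gap, smallness of the uniformly local $BV$ norm suffices, and convergence is exponential with an asymptotic phase (Theorem~\ref{Th.gap}). This answers the question left in \cite{DR1}. We impose no compatibility condition, no bound on the number of discontinuities and no symmetry or sign condition on the source. The shock need not belong to an extreme family, and the front may be undercompressive for the equilibrium system.

The main step is a damping estimate for the total variation. It is local in space, and its only structural input is the high-frequency part of the spectral assumption. To prove it we diagonalize the leading part of the source by a nonlocal change of unknown, in the spirit of Dafermos' redistribution of damping \cite{Da2}. We then run Glimm's scheme \cite{Gl} on the new unknown, in the form used in \cite{DH} for inhomogeneous systems and with the large shock tracked as in \cite{Ch}. Thanks to this estimate it is enough to control a time mollification of the flux. In the flux variable the nonlinear terms carry no space derivative, so pointwise bounds on a mollified Green function, of the type introduced in \cite{ZH,MZ1}, close the argument. The terms that do not gain decay from the conservation laws are concentrated near the front, and we control them by an integrability estimate in time.

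Section~\ref{s:main} contains the assumptions and statements. The damping estimate is proved in Section~\ref{s:damping}, the linear bounds in Section~\ref{s:linear} and the theorems in Section~\ref{s:nonlinear}. Section~\ref{s:comments} discusses what is left open.

\section{Asymptotic stability of fronts}\label{s:main}

\subsection{Assumptions}

The functions $f$ and $g$ are smooth. We split $U=(U_\I,U_\II)\in\RR^m\times\RR^{n-m}$, with $0\le m<n$, and assume that $g=(0,g_\II)$. Replacing $f(U)$ with $f(U)-\sigma U$, we may assume that the front is stationary. Its profile $\uU$ is not constant, is smooth up to the boundary on both sides of $0$, converges exponentially to $U_\pm$ at $\pm\infty$, and solves
\[
f(\uU)'=g(\uU)\ \text{ on }\RR^\star,\qquad [f(\uU)]=0,
\]
where $[\,\cdot\,]$ is the jump at $0$. We speak of the \emph{smooth case} if $[\uU]=0$ and of the \emph{shock case} otherwise.

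\begin{itemize}
\item[(H1)] Near the closure of the range of $\uU$, the eigenvalues of $f'$ are real, simple and nonzero, and each field is genuinely nonlinear or linearly degenerate.
\item[(H2)] In the shock case, the jump is a Lax shock satisfying Majda's condition: the eigenvectors of $f'(\uU(0^-))$ with negative eigenvalues, those of $f'(\uU(0^+))$ with positive eigenvalues, and $[\uU]$ form a basis of $\RR^n$.
\item[(H3)] At $U_\pm$, the eigenvalues of $\d_\II g_\II$ have negative real parts. If $m\geq1$, those of the equilibrium matrices
\[
A_\star^\pm=\big(\d_\I f_\I-\d_\II f_\I\,(\d_\II g_\II)^{-1}\d_\I g_\II\big)(U_\pm)
\]
are real, simple and nonzero. For some $c>0$ and all $\xi\in\RR$, the eigenvalues of $g'(U_\pm)-\mathrm i\xi f'(U_\pm)$ satisfy $\Re\lambda\le -c\,\xi^2/(1+\xi^2)$.
\end{itemize}

For $\Re\lambda>0$, let $E_\pm(\lambda)$ be the space of traces $(f'(\uU)V)(0^\pm)$ of the solutions to
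\[
\lambda V+(f'(\uU)V)'=g'(\uU)V,\qquad \pm x>0,
\]
that decay at $\pm\infty$. As recalled in Section~\ref{s:linear}, these spaces extend analytically to a neighborhood of $\{\Re\lambda\geq0\}$. Their dimensions add up to $n$ in the smooth case and to $n-1$ in the shock case. Using local analytic bases, the Evans and Evans--Lopatinski\u{\i} determinants are, respectively,
\[
\mathcal D(\lambda)=\det\big(E_-(\lambda),E_+(\lambda)\big),\qquad
\mathcal D(\lambda)=\det\big(E_-(\lambda),E_+(\lambda),\lambda[\uU]-[g(\uU)]\big).
\]
The last assumption is the standard notion of spectral stability \cite{MZ1,YZ,FR}.

\begin{itemize}
\item[(H4)] The only zero of $\mathcal D$ in $\{\Re\lambda\geq0\}$ is a simple zero at the origin.
\end{itemize}

\subsection{Statements}

For $1\le p\le\infty$ we set
\[
\|V\|_{BV^p}=\Big\|\Big(\|V\|_{L^1(k,k+2)}+TV\big(V;(k,k+2)\big)\Big)_{k\in\mathbb Z}\Big\|_{\ell^p}.
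\]
Thus $BV^1=L^1\cap BV$, the space $BV^\infty$ is the uniformly local $BV$ space, and $BV^p$ embeds in $L^p\cap L^\infty$.

By a \emph{solution} we mean a weak solution that is continuous in time with values in $L^1_{loc}$ and locally bounded in time with values in $BV^\infty$. Suppose that an entropy pair $(\mathsf e,\mathsf q)$ with $\mathsf e''>0$ is prescribed, and is strictly dissipated by the shock of $\uU$ if there is one. Then we also require $\d_t\mathsf e(U)+\d_x\mathsf q(U)\le \mathsf e'(U)g(U)$, and smallness thresholds may depend on the pair.

\begin{Theorem}\label{Th.relax}
Let $m\geq1$ and assume \textup{(H1)--(H4)}. There exist $\epsilon>0$ and $C>0$ such that for any $V_0$ with $\epsilon_0:=\|V_0\|_{BV^1}\le\epsilon$, there are a global solution $U$ to \eqref{eq} with initial data $\uU+V_0$ and a Lipschitz function $\psi$ with $\psi(0)=0$ satisfying
\begin{align*}
\|U(t,\cdot+\psi(t))-\uU\|_{BV^p}&\le C\epsilon_0\,(1+t)^{-\frac12(1-\frac1p)},&&t\geq0,\quad 1\le p\le\infty,\\
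|\psi'(t)|&\le C\epsilon_0\,(1+t)^{-\frac12},&&\text{a.e. }t\geq0.
\end{align*}
If $(U_+)_\I\neq(U_-)_\I$, then moreover $|\psi(t)|\le C\epsilon_0$ for all $t\ge0$.
\end{Theorem}

When $m=0$, we define the \emph{spectral gap} $\gamma_0$ as the supremum of the numbers $\gamma$ such that the eigenvalues of $g'(U_\pm)-\mathrm i\xi f'(U_\pm)$, $\xi\in\RR$, lie in $\{\Re\lambda\le-\gamma\}$ and $\mathcal D$ has no zero other than $0$ in $\{\Re\lambda>-\gamma\}$. We shall see that $\gamma_0>0$.

\begin{Theorem}\label{Th.gap}
Let $m=0$, assume \textup{(H1)--(H4)} and let $0<\gamma<\gamma_0$. There exist $\epsilon>0$ and $C>0$ such that for any $V_0$ with $\epsilon_0:=\|V_0\|_{BV^\infty}\le\epsilon$, there are a global solution $U$ to \eqref{eq} with initial data $\uU+V_0$, a Lipschitz function $\psi$ with $\psi(0)=0$ and a number $\psi_\infty$ satisfying
\[
\|U(t,\cdot+\psi(t))-\uU\|_{BV^\infty}+|\psi(t)-\psi_\infty|\le C\epsilon_0\,e^{-\gamma t},\qquad t\geq0.
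\]
\end{Theorem}

In the shock case $\psi$ is the position of the large shock. Theorem~\ref{Th.gap} applies in particular to Riemann shocks, for which $[g(\uU)]=0$.

\begin{Remark}
Nothing is assumed on the signs of the eigenvalues of $A_\star^\pm$ beyond what \textup{(H4)} implies. Theorem~\ref{Th.relax} therefore covers undercompressive fronts under perturbations that are merely integrable. Their viscous counterparts are treated in \cite{HZ} under algebraically localized perturbations.
\end{Remark}

As an example, consider the Saint-Venant equations with Froude number $0<\mathrm F<2$,
\[
\d_th+\d_xq=0,\qquad \d_tq+\d_x\Big(\frac{q^2}h+\frac{h^2}{2\mathrm F^2}\Big)=h-\frac{|q|q}{h^2}.
\]
Their fronts, the hydraulic shock profiles, are described in \cite{YZ}. Apart from the degenerate profile at the transition between smooth and discontinuous ones, they satisfy (H1)--(H3) with $m=1$ in the co-moving frame. It is proved in \cite{SYZ} that they satisfy (H4).

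\begin{Corollary}
The conclusions of Theorem~\ref{Th.relax} hold for every nondegenerate hydraulic shock profile with $0<\mathrm F<2$, smooth or discontinuous.
\end{Corollary}

\subsection{Reduction to a half-line}

We look for $U$ in the form $U(t,\psi(t)\pm y)=\uU(\pm y)+v^\pm(t,y)$, $y>0$, and set $v=(v^-,v^+)\in\RR^{2n}$ and $s=\psi'$. Away from $x=\psi(t)$, system \eqref{eq} reads
\begin{equation}\label{eq-v}
\d_tv+\d_yX=H(s,y,v),\qquad X=\Phi(s,y,v),
\end{equation}
with
\begin{align*}
\Phi^\pm&=\pm\big(f(\uU(\pm y)+v^\pm)-f(\uU(\pm y))-sv^\pm\big),\\
H^\pm&=g(\uU(\pm y)+v^\pm)-g(\uU(\pm y))+s\,\uU'(\pm y).
\end{align*}
We expand
\begin{equation}\label{quad}
\Phi=A(y)v+r_1,\qquad H=G(y)v+s\,b(y)+r_2,\qquad |r_1|+|r_2|\lesssim |v|\,(|v|+|s|),
\end{equation}
where $A$ and $G$ are block diagonal and $b(y)=(\uU'(-y),\uU'(y))$. If $\Pi$ is the projection on the components $\II$ of both blocks, then $\Pi G=G$ and $\Pi r_2=r_2$. Below $\theta\in(0,\frac12]$ is a rate of exponential localization, which may decrease from line to line.

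Let $P(y)$ be a smooth block diagonal matrix, converging exponentially with its derivatives to an invertible limit, such that $P^{-1}AP=\Lambda=\diag(\Lambda_i)$. An index $i$ is \emph{outgoing} if $\Lambda_i>0$ and \emph{incoming} if $\Lambda_i<0$. Set
\[
B=P^{-1}(G-A')P-\Lambda P^{-1}P',\qquad \gamma_i=-B_{ii}(\infty),\qquad \gamma_\infty=\min_i\gamma_i .
\]
As $\xi\to\infty$, the real parts of the eigenvalues in (H3) tend to the $-\gamma_i$. Hence $\gamma_\infty>0$, and $\gamma_0\le\gamma_\infty$ if $m=0$. Multiplying the $i$th column of $P$ by $\chi(y)>0$ adds $-\Lambda_i\chi'/\chi$ to $B_{ii}$, so we may and do assume that $B_{ii}\equiv-\gamma_i$. Define $N_{il}=B_{il}/(\Lambda_i-\Lambda_l)$ if $i\neq l$ are in the same block, and $N_{il}=0$ otherwise. Then
\begin{equation}\label{homological}
B-\Lambda N+N\Lambda=-\Gamma,\qquad \Gamma=\diag(\gamma_i).
\end{equation}

We complete \eqref{eq-v} with the boundary condition
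\begin{equation}\label{bc}
\cB\big(X(t,0),s(t)\big)=0,
\end{equation}
where $\cB$ is the linear map
\[
\cB(X,s)=\begin{cases}X^-+X^+-s[\uU]&\text{in the shock case},\\ (X^-+X^+,\ s-\ell\cdot X^+)&\text{in the smooth case}.\end{cases}
\]
In the shock case \eqref{bc} is the Rankine--Hugoniot condition. In the smooth case its first part forces $v^-(t,0)=v^+(t,0)$ for small $(v,s)$, and its second part defines the phase. There we choose $\ell$ with $\ell\cdot g(\uU(0))=-\gamma_\infty$, which is possible because $\uU$ is not constant. In both cases a small solution to \eqref{eq-v}--\eqref{bc} yields a weak solution to \eqref{eq}.

By (H1), (H2) and the implicit function theorem, near zero \eqref{bc} is equivalent, for $u=P^{-1}v$, to
\begin{equation}\label{bc-u}
\big(u_{\rm out}(t,0),s(t)\big)=\cR\big(u_{\rm in}(t,0)\big),
\end{equation}
with $\cR$ smooth and $\cR(0)=0$. In particular $|s|\lesssim|v(t,0)|$.

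\section{Damping of the total variation}\label{s:damping}

Given $\eta>0$, we use the following norms centered at a point $x\geq0$:
\[
\varpi_x(y)=e^{-\eta|y-x|},\qquad |v|_x=\int_0^\infty\varpi_x|v|\dd y,\qquad \|v\|_x=|v|_x+\int_{(0,\infty)}\varpi_x\,|\d_yv|.
\]
Note that $|v(x^+)|\lesssim\|v\|_x$ and $\|v\|_x\le e^{\eta|x-x'|}\|v\|_{x'}$.

\begin{Proposition}\label{P.damping}
Assume \textup{(H1)--(H3)} and let $0<\gamma<\gamma_\infty$. For any sufficiently small $\eta>0$ there is $C_0\ge1$ with the following property. For any $T>0$ there is $\epsilon_T>0$ such that any $v_0$ with $\sup_x\|v_0\|_x\le\epsilon_T$ generates a solution $(v,s)$ to \eqref{eq-v}--\eqref{bc} on $[0,T]$ satisfying, for all $x\geq0$ and $t\le T$,
\begin{equation}\label{damping}
\|v(t)\|_x\le C_0\,e^{-\gamma t}\|v_0\|_x+C_0\int_0^te^{-\gamma(t-\tau)}|v(\tau)|_x\dd\tau .
\end{equation}
\end{Proposition}

The rest of the section proves this proposition. Implicit constants may depend on $\gamma$ and $\eta$, but not on $x$, $T$ or the mesh.

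\subsection{A change of unknown}

The function $u=P^{-1}v$ solves
\begin{equation}\label{eq-u}
\d_tu+\d_y\big(F(s,y,u)\big)=R(s,y,u),\qquad F=P^{-1}\Phi,\quad R=P^{-1}H+(P^{-1})'\Phi .
\end{equation}
Subscripts $u$ and $y$ denote partial derivatives of such functions of $(s,y,u)$. We have $F(s,y,0)=0$, $R(s,y,0)=sP^{-1}b$, $F_u(0,y,0)=\Lambda$ and $(R-F_y)_u(0,y,0)=B$.

Fix $\beta=2+\sup|N|$ and set
\[
\cI u(y)=\int_0^ye^{-\beta(y-y')}u(y')\dd y',\qquad \varphi=\cI u,\qquad w=u-N\varphi .
\]
Conversely $w$ determines $\varphi$, hence $u=w+N\varphi$, through $\d_y\varphi=(N-\beta)\varphi+w$ and $\varphi(0)=0$. This gives $|\varphi(y)|\le\int_0^ye^{-2(y-y')}|w|\dd y'$. Thus for $\eta\le\frac12$ the norms $|\cdot|_x$ of $v$, $u$ and $w$ are equivalent, and so are their norms $\|\cdot\|_x$.

Let $u_b$ stand for the boundary value of $u$. Applying $\cI$ to \eqref{eq-u} gives $\d_t\varphi=\dot\varphi$, where
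\[
\dot\varphi:=-F+e^{-\beta y}F(s,0,u_b)+\cI(\beta F+R).
\]
For smooth solutions we thus have $\d_tw+F_u\d_yw=h$, with
\begin{equation}\label{def-h}
h=h[w,s,u_b]:=R-F_y-F_u\,\d_y(N\varphi)-N\dot\varphi .
\end{equation}
We take \eqref{def-h} as the definition of $h$ for arbitrary $(w,s,u_b)$. Since $\d_y\varphi=u-\beta\varphi$,
\[
h=\big(R-F_y-F_uNu+NF\big)-F_u(N'-\beta N)\varphi-N\big(e^{-\beta y}F(s,0,u_b)+\cI(\beta F+R)\big).
\]
The first bracket is a function of $(s,y,u)$. By \eqref{homological} its derivative in $u$ is $-\Gamma+O(|s|+|u|)$. The bracket and its derivative in $y$ are $O(|u|+e^{-\theta y}|s|)$. The functions $\varphi$, $e^{-\beta y}F(s,0,u_b)$ and $\cI(\beta F+R)$ are $O(L)$ and their derivatives are $O(|w|+L)$, where
\[
L(y)=\int_0^ye^{-(y-y')}|w|\dd y'+e^{-\theta y}(|s|+|u_b|).
\]
Therefore, if $|w|+|s|+|u_b|\lesssim\varepsilon$ with $\varepsilon$ small and $0\le y'-y\le1$, we have $|h|\lesssim|w|+L$ and
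\begin{equation}\label{diff-h}
\big|h(y')-h(y)+\Gamma\big(w(y')-w(y)\big)\big|\lesssim\varepsilon\,|w(y')-w(y)|+(y'-y)\sup_{[y,y']}(|w|+L).
\end{equation}

\subsection{The scheme}

For frozen $(s,y)$, the flux $F(s,y,\cdot)$ defines two uncoupled strictly hyperbolic systems. The parameter $s$ shifts their speeds and does not affect their wave curves. We measure an elementary $i$-wave by the jump of $u_i$ across it. We use the following facts for small states, uniformly in $y$. The first two are classical; see \cite{Gl}, \cite[Chapters~17 and~19]{Sm} or \cite{Br}.

\begin{itemize}
\item[(R1)] The Riemann problem between $u_l$ and $u_r$ is solved by a fan with strengths
\[
\Sigma(y,u_l,u_r)=M(y,u_l,u_r)(u_r-u_l)\in\RR^{2n}.
\]
The maps $\Sigma$ and $\d_y\Sigma$ have Lipschitz derivatives in the states. Hence $M$ can be chosen Lipschitz, with $M(y,0,0)=\mathrm{Id}$ and $\d_yM=O(|u_l|+|u_r|)$.
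\item[(R2)] If $\alpha=\Sigma(y,u_l,u_m)$ and $\alpha'=\Sigma(y,u_m,u_r)$, then
\[
\Sigma(y,u_l,u_r)=\alpha+\alpha'+O(d(\alpha,\alpha')).
\]
Here $d(\alpha,\alpha')$ is the sum of $|\alpha_i||\alpha'_l|$ over the approaching pairs: $i$ and $l$ are in the same block, and either $\Lambda_i>\Lambda_l$, or $i=l$ is genuinely nonlinear and one of the two waves is a shock. The function $d$ is subadditive in each argument.
\item[(R3)] For any small $u_r$ there is a unique small triple $(u_b,s,\alpha_0)$ such that $(u_b,s)$ satisfies \eqref{bc-u} and $\alpha_0=\Sigma(0,u_b,u_r)$ has only outgoing components. It is a Lipschitz function of $u_r$, vanishing at $0$.
\end{itemize}
The last fact follows from the implicit function theorem. Indeed, at the linear level the incoming components of $u_b$ are those of $u_r$, and they determine the other unknowns.

Let $y_k=k\Delta y$ and $t_j=j\Delta t$. We fix the ratio $\Delta y/\Delta t$ and $c_0\in(0,\frac12)$ so that all wave speeds have modulus in $(c_0,\frac12)\,\Delta y/\Delta t$. Let $(\vartheta_j)$ be independent and uniformly distributed on $(0,1)$. The function $w^j$ has constant value $w^j_k$ on each cell $[y_k,y_{k+1})$, $k\geq0$, and $w^0$ consists of the cell averages of the initial value of $w$. Given $w^j$, let $\varphi^j$ be the associated function $\varphi$ and set $\pi_k^j=N(y_k)\varphi^j(y_k)$, so that $\pi^j_0=0$. We obtain $w^{j+1}$ in three steps.

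\begin{enumerate}
\item Applying (R3) to $w^j_0$ gives $(u_b^j,s^j,\alpha_0^j)$ and a fan issued from $y_0$. For $k\ge1$ we solve at $y_k$ the Riemann problem with flux $F(s^j,y_k,\cdot)$ between $w^j_{k-1}+\pi^j_k$ and $w^j_k+\pi^j_k$, and call its strengths $\alpha^j_k$. For $t_j\le t<t_{j+1}$ and $|y-y_k|<\Delta y/2$, we denote the $k$th fan by $u^\Delta$ and set $w^\Delta=u^\Delta-\pi_k^j$.
\item We sample: $\tw$ has value $\tw_k=w^\Delta(t_{j+1}^-,y_k+\vartheta_j\Delta y)$ on the $k$th cell.
\item We add the source: $w^{j+1}_k=\tw_k+\Delta t\;h[\tw,s^j,u_b^j](y_k)$.
\end{enumerate}

We drop the index $j$ when no confusion can arise. The sampling points cut each fan into at most two portions. For $k\geq1$, we assign to $y_k$ the portions lying between the sampling points of cells $k-1$ and $k$. There are two of them, possibly empty, coming from adjacent fans. Let $\ta_k$ be the sum of their strengths and $D_k$ their interaction amount $d$. To the left of the first sampling point lies a portion of the boundary fan, whose strengths we call $\ta_0$. If $\vartheta_j>\frac12$, some incoming waves from $y_1$ may also lie there. We say that these are \emph{absorbed} and denote their total strength by $J$.

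In this bookkeeping an outgoing wave stays in place or moves by one node to the right, and an incoming wave stays in place or moves by one node to the left. All outgoing waves move if $\vartheta_j<c_0$, and all incoming waves move if $\vartheta_j>1-c_0$.

Fix $x\geq0$ and write $\varpi_k=\varpi_x(y_k)$ and $W=\sum_{k\geq0}\varpi_k|\alpha_k|$. By (R1) and (R3), $W+|w^j|_x$ is equivalent to $\|w^j\|_x$.

\begin{Lemma}\label{L.step}
Let $\eta\le\theta/2$, let $\varepsilon\geq\Delta y$ be small, and assume that $\sup_{x'}\|w^j\|_{x'}\le\varepsilon$. Then $\alpha^{j+1}_k=(\mathrm{Id}-\Delta t\,\Gamma)\,\ta_k+e_k$, where $e_0$ has only outgoing components and
\begin{align}
|e_0|+|u_b^{j+1}-u_b^j|&\lesssim J+\Delta t\,|w_0^j|,\label{e0}\\
\sum_{k\geq1}\varpi_k|e_k|&\lesssim\sum_{k\geq1}\varpi_kD_k+\Delta t\,\big(\varepsilon W+|w^j|_x+\varpi_0|w_0^j|\big),\label{ek}\\
|w^{j+1}-w^j|_x&\lesssim\Delta t\,\big(W+|w^j|_x\big).\label{lip}
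\end{align}
\end{Lemma}

\begin{proof}
We have $|\tw-w^j|_x\lesssim\Delta y\,W$ and $|s^j|+|u_b^j|+|\alpha_0^j|\lesssim|w_0^j|$. The function $L$ associated with $(\tw,s^j,u_b^j)$ satisfies $|L|_x\lesssim|\tw|_x+\varpi_0|w^j_0|$, and $\varpi_0|w^j_0|\lesssim\|w^j\|_x$. This gives \eqref{lip}. As \eqref{lip} holds for every center, $|\pi^{j+1}_k-\pi^j_k|\lesssim\varepsilon\Delta t$. Moreover $|\pi^j_{k+1}-\pi^j_k|\lesssim\varepsilon\Delta t$ and $|h|\lesssim\varepsilon$.

Let $k\geq1$ and $\widehat\alpha_k=\Sigma(y_k,\tw_{k-1}+\pi^j_k,\tw_k+\pi^j_k)$. One of the two portions assigned to $y_k$ was computed with the parameters $(y,\pi)$ of a neighboring node. By (R1), recomputing it with those of $y_k$ changes its strengths by a relative amount $O(\varepsilon\Delta t)$. Then (R2) yields
\[
\widehat\alpha_k=\ta_k+O\Big(D_k+\varepsilon\Delta t\sum_{|l-k|\le1}|\alpha_l|\Big).
\]
From $\widehat\alpha_k$ to $\alpha_k^{j+1}$, both states move by $O(\varepsilon\Delta t)$, and their difference changes by $\Delta t\,(h(y_k)-h(y_{k-1}))$. By (R1) and \eqref{diff-h},
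\[
\alpha_k^{j+1}=(\mathrm{Id}-\Delta t\,\Gamma)\,\widehat\alpha_k+O\Big(\varepsilon\Delta t\,|\widehat\alpha_k|+\Delta t\,\Delta y\sup_{[y_{k-1},y_k]}(|\tw|+L)\Big).
\]
Summing with the weights $\varpi_k$ and using $\Delta y\le\varepsilon$ gives \eqref{ek}.

If $\vartheta_j<\frac12$, the state $\tw_0$ belongs to the boundary fan, and (R3) applied to $\tw_0$ returns exactly $(u_b^j,s^j,\ta_0)$. Otherwise $\ta_0=\alpha_0^j$ and $\tw_0=w_0^j+O(J)$. In both cases $|h(0)|\lesssim|w_0^j|+J$, and \eqref{e0} follows from the Lipschitz dependence in (R3).
\end{proof}

\subsection{The discrete damping estimate}

Let $\chi(y)=\min(y/2,1)$. Given constants $A_0\geq1$ and $\delta\in(0,1]$, define
\[
\omega_i(y)=2-\chi(y/\delta)\quad(i\text{ outgoing}),\qquad \omega_i(y)=A_0\big(1+\chi(y/\delta)\big)\quad(i\text{ incoming}).
\]
The factor $A_0$ pays for reflections at the boundary, and the steep slope near $0$ pays for the trace $w_0$. Set
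\[
Y=\sum_{k,i}\varpi_k\,\omega_i(y_k)|\alpha_{k,i}|,\qquad
\cQ=\sum_{k<l}\varpi_k\,\big(1-(y_l-y_k)\big)_+\,d(\alpha_k,\alpha_l).
\]
Under the assumptions of Lemma~\ref{L.step}, $\cQ\lesssim\varepsilon W$. Let $Z_{\rm out}$ and $Z_{\rm in}$ be the total strengths of the outgoing and incoming waves at the nodes $y_k\le\delta$, and set
\[
Z=Z_{\rm out}+Z_{\rm in},\qquad \widetilde Z=\mathbf 1_{\vartheta_j<c_0}Z_{\rm out}+\mathbf 1_{\vartheta_j>1-c_0}Z_{\rm in}.
\]
Given $\vartheta_0,\dots,\vartheta_{j-1}$, the expectation of $\widetilde Z$ is $c_0Z$.

Pick $\gamma'\in(\gamma,\gamma_\infty)$. When a wave moves, $\varpi$ is multiplied by at most $e^{\eta\Delta y}$. We take $\eta\le\theta/2$ so small that $\eta\,\Delta y/\Delta t<\gamma_\infty-\gamma'$. The weight $\omega_i$ of a moving wave does not increase, and it decreases by at least $\Delta y/(2\delta)$ if the wave starts from $y_k\le\delta$. Hence, for small $\Delta y$,
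\begin{equation}\label{Y}
Y^{j+1}\le(1-\gamma'\Delta t)\,Y-\frac{A_0}2\varpi_0J-\frac c\delta\,\Delta t\,\varpi_0\widetilde Z+2\varpi_0|e_0|+2A_0\sum_{k\geq1}\varpi_k|e_k|,
\end{equation}
with $c>0$ independent of $\delta$.

We turn to $\cQ$. Cutting a fan creates no approaching pair, and the order of the portions is preserved. When the portions move, the weight of a pair $(k,l)$ changes by $O(\Delta y)\,\varpi_k\mathbf 1_{y_l-y_k\le2}$. Pairs that meet at a node disappear from $\cQ$, as do absorbed waves. By subadditivity, the value of $\cQ$ on the strengths $\ta_k$ is at most $\cQ-\frac12\sum\varpi_kD_k+C\varepsilon\Delta t\,W$. Now $|d(\alpha,\alpha')-d(\widehat\alpha,\alpha')|\lesssim|\alpha-\widehat\alpha||\alpha'|$, and likewise in the second argument. The total strength on any interval of length $2$ is $O(\varepsilon)$. We deduce that
\begin{equation}\label{Q}
\cQ^{j+1}\le\cQ-\frac12\sum_{k\geq1}\varpi_kD_k+C\varepsilon\Big(\Delta t\,W+\sum_{k\geq0}\varpi_k|e_k|\Big).
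\end{equation}

Set $\Upsilon=Y+A_1\cQ+c_1|w|_x$ and combine \eqref{e0}--\eqref{Q}. We choose, in this order, $A_0$ large to absorb the terms in $J$, then $A_1$ large to absorb those in $D_k$, and then $c_1$ and $\varepsilon$ small to absorb those in $\Delta t\,W$ and $\Delta t\,\cQ$ into $(\gamma'-\gamma)\Delta t\,Y$. Then $\Upsilon$ is equivalent to $\|w\|_x$ and
\[
\Upsilon^{j+1}+\varpi_0J\le(1-\gamma\Delta t)\Upsilon^j+C\Delta t\,\big(|w^j|_x+\varpi_0|w_0^j|\big)-\frac c\delta\,\Delta t\,\varpi_0\widetilde Z,
\]
with $C$ independent of $\delta$. Finally $|w_0^j|\lesssim Z+\delta^{-1}\int_0^\delta|w^j|\dd y$. Fixing $\delta$ small enough, we arrive at
\begin{equation}\label{Ups}
\Upsilon^{j+1}+\varpi_0J^j\le(1-\gamma\Delta t)\Upsilon^j+C\Delta t\,|w^j|_x+C\Delta t\,\varpi_0\big(Z^j-c_0^{-1}\widetilde Z^j\big).
\end{equation}

In particular $\Upsilon^{j+1}\le(1+C\Delta t)\Upsilon^j$, for every center $x$ and every choice of the $\vartheta_j$. By induction, if $\epsilon_T$ is small enough, the scheme is defined up to time $T$ and satisfies $\sup_x\|w^j\|_x\le\varepsilon$. Iterating \eqref{Ups} gives
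\begin{equation}\label{discrete}
\Upsilon^j\le(1-\gamma\Delta t)^j\big(\Upsilon^0+C\varpi_0\,\mathcal M^j\big)+C\Delta t\sum_{l<j}(1-\gamma\Delta t)^{j-1-l}|w^l|_x,
\end{equation}
where
\[
\mathcal M^j=\Delta t\sum_{l<j}(1-\gamma\Delta t)^{-1-l}\big(Z^l-c_0^{-1}\widetilde Z^l\big)
\]
is a martingale that does not depend on $x$. By Doob's inequality, $\max_{t_j\le T}|\mathcal M^j|$ is $O(\Delta t^{1/2})$ in mean square for fixed $T$. It therefore tends to $0$ almost surely along $\Delta y\in2^{-\NN}$.

\subsection{Convergence}

In this subsection $T$ is fixed and constants may depend on it. The functions $w^\Delta$ are bounded in $BV_{loc}$, and by \eqref{lip} they are Lipschitz in time with values in $L^1_{loc}$, up to $O(\Delta t)$. Summing \eqref{Ups} with $x=0$ bounds $\sum_jJ^j$. By \eqref{e0}, the functions $u_b^\Delta$ and $s^\Delta$, equal to $u_b^j$ and $s^j$ on $[t_j,t_{j+1})$, thus have bounded variation in time. By Helly's theorem, along a subsequence $w^\Delta(t)\to w(t)$ in $L^1_{loc}$ for every $t$, and $(u_b^\Delta,s^\Delta)\to(u_b,s)$ pointwise. Then the $\varphi^j$ converge locally uniformly to the function $\varphi$ associated with $w$. The difference quotients of $\pi^j_k$ in $t$ and $y$ are bounded and converge weakly-$\star$ to those of $N\varphi$. The discrete sources converge in $L^1_{loc}$ to $h[w,s,u_b]$.

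Let $(\mathfrak e(y,u),\mathfrak q(s,y,u))$ be either $\pm(u_i,F_i)$, or the prescribed entropy pair on one side of the curve, written in the variables of \eqref{eq-u}. In both cases $\mathfrak q_u=\mathfrak e_uF_u$. Each fan satisfies $\d_t\mathfrak e+\d_y\mathfrak q\le0$ with frozen parameters. Test these inequalities against a smooth nonnegative function with compact support, which may reach $y=0$ and $t=0$, and sum over the fans. Besides the initial term and the boundary flux $\mathfrak q(s^\Delta,0,u_b^\Delta)$, there are three contributions.

\emph{Changes of parameters in space.} At the midpoint of the $k$th cell $w^\Delta=w_k^j$, and $\mathfrak q$ jumps by $\Delta y\,\mathfrak q_y+\mathfrak q_u(\pi^j_{k+1}-\pi^j_k)+O(\Delta y^2)$.

\emph{Source and changes of parameters in time.} After sampling, $\mathfrak e$ jumps by $\mathfrak e_u(\Delta t\,h+\pi_k^{j+1}-\pi_k^j)+O(\Delta t^2)$.

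\emph{Sampling.} Given the past, $\tw_k$ is the value of $w^\Delta(t_{j+1}^-)$ at a uniformly chosen point of the $k$th cell. On this cell the test function and the frozen parameters oscillate by $O(\Delta y)$, and $w^\Delta$ by $O(|\alpha_k|+|\alpha_{k+1}|)$. So the sampling errors add up to $O(\Delta y)$ plus a martingale with $O(1/\Delta t)$ increments of size $O(\Delta y)$. Almost surely they tend to $0$ along $\Delta y\in2^{-\NN}$, for all test functions in a countable dense family.

We fix a realization for which these errors and $\max_j|\mathcal M^j|$ tend to $0$, and then extract the subsequence above. In the first two contributions, each weakly convergent factor is multiplied by a bounded strongly convergent one. Using \eqref{def-h}, we find in the limit, with $u=w+N\varphi$,
\begin{equation}\label{limit}
\begin{aligned}
\d_t\big(\mathfrak e(y,u)\big)+\d_y\big(\mathfrak q(s,y,u)\big)&\le\mathfrak q_y+\mathfrak q_u\,\d_y(N\varphi)+\mathfrak e_u\big(h+N\d_t\varphi\big)\\
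&=\mathfrak q_y+\mathfrak e_u\big(R-F_y+N(\d_t\varphi-\dot\varphi)\big).
\end{aligned}
\end{equation}
The choices $\pm(u_i,F_i)$ give $\d_tu+\d_yF=R+N(\d_t\varphi-\dot\varphi)$, with boundary flux $F(s,0,u_b)$. Applying $\cI$, we get
\[
\d_t\varphi-\dot\varphi=\cI\big(N(\d_t\varphi-\dot\varphi)\big).
\]
Since $\cI N$ has norm less than $1$ on $L^\infty$, it follows that $\d_t\varphi=\dot\varphi$, and \eqref{eq-u} holds. As $F(s,0,\cdot)$ is injective near $0$, the trace of $u$ is $u_b$ for almost every $t$, and \eqref{bc} holds.

For the entropy pair, the chain rule identifies the right-hand side of \eqref{limit} with $\mathsf e'(U)g(U)$. This proves the entropy inequality off the curve $x=\psi(t)$. On the curve, either the two traces of $U$ agree, or they form a small perturbation of a strictly dissipative shock.

Finally \eqref{damping} follows from \eqref{discrete}, by lower semicontinuity on the left and dominated convergence on the right. The constants in \eqref{discrete} do not depend on $T$. This proves Proposition~\ref{P.damping}.\qed

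\section{Linear equations}\label{s:linear}

In terms of the flux, the resolvent problem associated with \eqref{eq-v}--\eqref{bc} is
\begin{equation}\label{res}
X'=\bA(y,\lambda)X+s\,b+\cF,\qquad\cB(X(0),s)=0,\qquad\bA=(G-\lambda)A^{-1},
\end{equation}
with unknown $(X,s)$. We denote by $a_j$ the $2m$ eigenvalues of $-A_\star^-$ and $A_\star^+$. Below, $\sum_z$ is the sum over the finitely many expressions
\begin{equation}\label{z}
z=\frac{|y-y'|}{|a_j|}\qquad\text{and}\qquad z=\frac y{|a_j|}+\frac{y'}{|a_k|}.
\end{equation}
For $t,z\geq0$ we set
\[
\cE(t,z)=\frac{(1+t+z)^{1/2}}{1+t+z+(t-z)^2}.
\]
This function is symmetric in $(t,z)$, and one checks directly that
\begin{equation}\label{E}
\cE(t,z)\le(1+t)^{-\frac12},\quad\int_0^\infty\cE(t,z)\dd z\lesssim1,\quad\cE(t,z)\lesssim(1+z')^2\,\cE(t,z+z')\quad(z'\geq0).
\end{equation}

\begin{Proposition}\label{P.linear}
Assume \textup{(H1)--(H4)}. For $\Re\lambda>0$ and bounded $\cF$, problem \eqref{res} has a unique bounded solution, of the form $X(y)=\int_0^\infty K(y,y';\lambda)\cF(y')\dd y'$. For $\rho\in\mathcal C_c^\infty((0,\infty))$ with Laplace transform $\widehat\rho$, set
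\[
S(t,y,y')=\frac1{2\pi\mathrm i}\int_{\Re\lambda=1}e^{\lambda t}\,\widehat\rho(\lambda)\,K(y,y';\lambda)\dd\lambda .
\]
Then $S$ vanishes for $t\le0$. For $t\geq0$ the following bounds hold, with $\theta>0$ independent of $\rho$.

\textup{(i)} If $m\geq1$, then
\[
|S|\lesssim\sum_z\cE(t,z),\qquad|\d_tS|+|S\,\Pi|\lesssim\sum_z\Big((1+t+z)^{-\frac12}+e^{-\theta y'}\Big)\,\cE(t,z).
\]

\textup{(ii)} If $m=0$, then $\gamma_0>0$, and $|S|+|\d_tS|\lesssim e^{-\gamma t-\theta|y-y'|}$ for any fixed $\gamma<\gamma_0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the limiting matrix.} Let $\bA_\infty(\lambda)=\bA(\infty,\lambda)$. It has the eigenvalue $\mathrm i\xi$ exactly when $\lambda$ is an eigenvalue of $(G-\mathrm i\xi A)(\infty)$. By (H3) it is thus hyperbolic for $\Re\lambda\geq0$, $\lambda\neq0$. If $m=0$, it is hyperbolic on a larger half-plane, containing $\{\Re\lambda>-\gamma_0\}$. Letting $\lambda\to+\infty$ shows that the rank of its stable projection $\Pi_s(\lambda)$ is the number of outgoing indices. This number is $n$ in the smooth case and $n-1$ in the shock case. Set
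\[
\cG(z;\lambda)=\mathbf 1_{z>0}\,e^{z\bA_\infty}\Pi_s-\mathbf 1_{z<0}\,e^{z\bA_\infty}(\mathrm{Id}-\Pi_s).
\]
Near a point of hyperbolicity, $\cG=O(e^{-\theta|z|})$.

Now let $m\geq1$ and $\lambda$ be close to $0$. We argue block by block. The range of $\bA_\infty(0)$ is that of $\Pi$, and its kernel is $(A\ker G)(\infty)$. On this kernel, parametrized by the components $\I$ of $\ker G$, the projection on the components $\I$ is the invertible matrix $\pm A_\star^\pm$. So $0$ is a semisimple eigenvalue. It splits into analytic eigenvalues $\mu_j(\lambda)=-\lambda/a_j+O(\lambda^2)$, with analytic projections $\Pi_j(\lambda)$ that satisfy $\Pi_j(0)\Pi=0$. The other eigenvalues stay away from the imaginary axis. The last condition in (H3) gives
\begin{equation}\label{mu}
a_j\mu_j(\lambda)=-\lambda+\beta_j\lambda^2+O(\lambda^3),\qquad\beta_j>0 .
\end{equation}
Hence $\Pi_s$ and $\cG$ extend analytically to a neighborhood of $0$, where
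\begin{equation}\label{G}
\cG(z;\lambda)=\sum_{a_j>0}\mathbf 1_{z>0}\,e^{\mu_jz}\Pi_j-\sum_{a_j<0}\mathbf 1_{z<0}\,e^{\mu_jz}\Pi_j+O(e^{-\theta|z|}).
\end{equation}
Here and below, remainders are analytic in $\lambda$. We shrink the neighborhood so that the $|\mu_j|$ are much smaller than $\theta$.

\emph{Step 2: bounded frequencies.} Since $\bA-\bA_\infty$ decays exponentially in $y$, the conjugation lemma of M\'etivier and Zumbrun \cite{MeZ} applies. Near any $\lambda_0$ it provides an invertible matrix $\mathcal T(y,\lambda)$, analytic in $\lambda$, with $\mathcal T^{\pm1}=\mathrm{Id}+O(e^{-\theta y})$ and $\mathcal T'=\bA\mathcal T-\mathcal T\bA_\infty$. The space $\mathcal T(0)\operatorname{Ran}\Pi_s$ is the analytic extension of $E_-\times E_+$. For $\Re\lambda>0$, the bounded solutions to the differential equation in \eqref{res} are
\[
X(y)=\mathcal T(y)\Big(e^{y\bA_\infty}X_s+\int_0^\infty\cG(y-y')\,\mathcal T^{-1}(y')\,(sb+\cF)(y')\dd y'\Big),\qquad X_s\in\operatorname{Ran}\Pi_s .
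\]
The boundary condition is a square linear system for $(X_s,s)$. Its coefficients are analytic near $\lambda_0$, and this includes $\lambda_0=0$ because $b$ decays exponentially.

To compute its determinant for $\Re\lambda>0$, we may use any bounded solution to $X'=\bA X+b$ in the column of $s$. Differentiating the profile equation shows that
\[
\lambda^{-1}Ab=\lambda^{-1}\big(-g(\uU(-y)),\,g(\uU(y))\big)
\]
is one. Thus the determinant is $\pm\mathcal D(\lambda)/\lambda$ in the shock case and $\pm\mathcal D(\lambda)(\lambda+\gamma_\infty)/\lambda$ in the smooth case. By (H4) it does not vanish for $\Re\lambda\geq0$, nor for $\Re\lambda>-\gamma_0$ if $m=0$. Solving for $(X_s,s)$, we get
\begin{equation}\label{K}
K(y,y';\lambda)=\mathcal T(y)\,\cG(y-y')\,\mathcal T^{-1}(y')+\mathcal O(y)\,\cG(-y')\,\mathcal T^{-1}(y'),
\end{equation}
where
\[
\mathcal O(y)=\mathcal T(y)\Big(e^{y\bA_\infty}\Pi_sC_1(\lambda)+\int_0^\infty\cG(y-y'')(\mathcal T^{-1}b)(y'')\dd y''\;C_2(\lambda)\Big)
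\]
and $C_1$, $C_2$ are analytic. Near a point of hyperbolicity this gives
\begin{equation}\label{Kexp}
|K(y,y';\lambda)|\lesssim e^{-\theta|y-y'|}.
\end{equation}

If $m\geq1$ and $\lambda$ is close to $0$, then \eqref{G} yields $\mathcal O(y)=\sum_{a_j>0}e^{\mu_jy}\mathcal O_j(\lambda)+O(e^{-\theta y})$. Inserting this and \eqref{G} in \eqref{K}, we see that $K$ is the sum of a remainder $O(e^{-\theta|y-y'|})$ and of finitely many \emph{slow terms}
\begin{equation}\label{slow}
e^{\mu_j(\lambda)y_1-\mu_k(\lambda)y_2}\,\mathsf c(y,y';\lambda),\qquad a_j>0>a_k .
\end{equation}
The coefficient $\mathsf c$ is analytic in $\lambda$ and uniformly bounded. The pair $(y_1,y_2)$ is one of
\[
((y-y')_+,0),\quad(0,(y'-y)_+),\quad(y,y'),\quad(y,0),\quad(0,y').
\]
(An index is omitted when the corresponding $y_1$ or $y_2$ is identically zero.) In the first case $\mathsf c$ vanishes for $y<y'$, and in the second for $y>y'$. In the fourth $\mathsf c=O(e^{-\theta y'})$, and in the fifth $\mathsf c=O(e^{-\theta y})$. Except in the fourth case, the last factor of $\mathsf c$ is of the form $\Pi_l(\lambda)\mathcal T^{-1}(y')$. Since $\Pi_l(0)\Pi=0$, we have in all cases
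\begin{equation}\label{gain}
\mathsf c(y,y';0)\,\Pi=O(e^{-\theta y'}).
\end{equation}

\emph{Step 3: large frequencies.} Let $\gamma<\gamma_\infty$, $\Re\lambda\geq-\gamma$ and $|\lambda|$ be large. With $X=APu$, the equation becomes $\Lambda u'=(B-\lambda)u+P^{-1}(sb+\cF)$. Substitute
\[
u=(\mathrm{Id}-\lambda^{-1}N\Lambda)\,\widetilde u+\lambda^{-1}s\,P^{-1}b .
\]
By \eqref{homological} and the linearization of \eqref{bc-u}, problem \eqref{res} turns into
\begin{gather*}
\widetilde u'=-\Lambda^{-1}(\lambda+\Gamma)\,\widetilde u+O(|\lambda|^{-1})\,\widetilde u+O(|\lambda|^{-1}e^{-\theta y})\,s+O(1)\,\cF,\\
(\widetilde u_{\rm out}(0),s)=\big(\cR'(0)+O(|\lambda|^{-1})\big)\,\widetilde u_{\rm in}(0).
\end{gather*}
Without the two terms $O(|\lambda|^{-1})$ in the first line, the system is diagonal. It is solved by integrating the incoming components from $\infty$ and then the outgoing ones from $0$. Its kernel is $O(e^{-\theta|y-y'|})$ uniformly in $\lambda$, because $\Re\lambda+\gamma_i\geq\gamma_\infty-\gamma$. The omitted terms are restored by a Neumann series, after halving $\theta$. So \eqref{res} is uniquely solvable and \eqref{Kexp} holds uniformly in this region.

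In particular $\mathcal D$ has no large zero in $\{\Re\lambda\geq-\gamma\}$, whence $\gamma_0>0$ when $m=0$. Moving the contour to $\Re\lambda=+\infty$ shows that $S=0$ for $t\le0$. When $m=0$, compactness gives \eqref{Kexp} uniformly on $\{\Re\lambda\geq-\gamma\}$ for $\gamma<\gamma_0$. Since $\widehat\rho$ decays rapidly in vertical strips, moving the contour to $\Re\lambda=-\gamma$ proves (ii).

\emph{Step 4: the slow terms.} Let $m\geq1$. Choose $r>0$ and then $\theta_1>0$ so small that the following three properties hold. The decomposition \eqref{slow} is valid for $|\lambda|<3r$. Estimate \eqref{Kexp} is valid for $\Re\lambda\geq-\theta_1r^2$ and $|\Im\lambda|\geq r$. Along $\lambda(\omega)=\mathrm i\omega-\theta_1\omega^2$, $|\omega|\le r$, expansion \eqref{mu} takes the form
\[
a_j\mu_j(\lambda(\omega))=-\mathrm i\omega-\omega^2\nu_j(\omega),\qquad\Re\nu_j\geq\theta_1,
\]
with $\nu_j$ smooth.

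For fixed $(y,y')$, we move the contour to $\lambda=\mathrm i\omega-\theta_1\min(\omega^2,r^2)$, $\omega\in\RR$. The part $|\omega|\geq r$ contributes $O(e^{-\theta(t+|y-y'|)})$ to $S$ and $\d_tS$. So does the remainder $O(e^{-\theta|y-y'|})$ on the part $|\omega|\le r$, after this arc is replaced with its chord. These contributions satisfy the bounds in (i).

For a slow term, set $z=y_1/a_j+y_2/|a_k|$ and $\Theta=1+t+z$. Its contribution is
\[
\int_{-r}^re^{\mathrm i\omega(t-z)}\,\mathsf a(\omega)\dd\omega,\qquad
\mathsf a=\frac{\lambda'(\omega)}{2\pi\mathrm i}\,\widehat\rho\;\mathsf c\;\exp\Big(-\omega^2\Big(\theta_1t+\nu_j\frac{y_1}{a_j}+\nu_k\frac{y_2}{|a_k|}\Big)\Big).
\]
We have $|\d_\omega^l\mathsf a|\lesssim\Theta^{l/2}e^{-c\,\omega^2\Theta}$ for $l\le2$. We estimate the integral directly if $|t-z|\le\Theta^{1/2}$, and after two integrations by parts otherwise. The endpoint terms are $O(e^{-c\Theta})$, and we obtain $O(\cE(t,z))$. If $\mathsf c$ vanishes at $\lambda=0$, the bounds on $\mathsf a$, and hence the result, gain a factor $\Theta^{-1/2}$.

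For $\d_tS$, the coefficient is $\lambda\mathsf c$, which vanishes at $0$. For $S\,\Pi$, it is by \eqref{gain} the sum of a coefficient that vanishes at $0$ and of one that is $O(e^{-\theta y'})$. In the first three cases of \eqref{slow}, $z$ is one of the expressions \eqref{z}. In the last two we reduce to these by the last inequality in \eqref{E}, using half of the exponential decay of $\mathsf c$. This proves (i).
\end{proof}

\section{The nonlinear problem}\label{s:nonlinear}

We build solutions by applying Proposition~\ref{P.damping} on consecutive time intervals of a fixed length $T$. Given such a solution on $[0,t_\star]$, $t_\star\in T\NN$, we extend $v$, $X$, $s$, $r_1$ and $r_2$ by zero to other times. We set $X^\rho=\rho*X$, where the convolution is in time.

\subsection{Reduction to the mollified flux}

\begin{Lemma}\label{L.reduction}
Let $0<\gamma<\gamma_\infty$ and let $\eta$ be small enough. There exist $T>0$, $\epsilon_\star>0$ and $\rho\in\mathcal C_c^\infty((0,\infty))$ such that, if $\sup_{t,x}\|v(t)\|_x\le\epsilon_\star$, then for all $x\geq0$ and $t\le t_\star$,
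\begin{equation}\label{reduction}
\|v(t)\|_x\lesssim e^{-\gamma t}\|v_0\|_x+\int_0^te^{-\gamma(t-\tau)}|X^\rho(\tau)|_x\dd\tau,
\end{equation}
uniformly in $t_\star$. Moreover, viewing $S(t)$ as an integral operator,
\begin{equation}\label{Duhamel}
X^\rho(t)=S(t)v_0+\int_0^t\Big(\d_tS(t-\tau)\,A^{-1}r_1(\tau)+S(t-\tau)\,\Pi\,\big(r_2-GA^{-1}r_1\big)(\tau)\Big)\dd\tau .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\gamma<\gamma_1<\gamma_2<\gamma_\infty$. Apply Proposition~\ref{P.damping} with rate $\gamma_2$, and choose $T$ such that $C_0e^{-\gamma_2T}\le e^{-\gamma_1T}$. By induction over the time intervals,
\begin{equation}\label{concat}
\|v(t)\|_x\le C_0e^{-\gamma_1t}\|v_0\|_x+C_0^2\int_0^te^{-\gamma_1(t-\tau)}|v(\tau)|_x\dd\tau,\qquad t\le t_\star .
\end{equation}
Let $\rho\geq0$ have integral $1$ and support in $(0,\kappa)$, with $\kappa\le1$. By \eqref{eq-v} and \eqref{bc-u}, $|v(t)-v(t')|_x\lesssim\int_{t'}^t\|v(\tau)\|_x\dd\tau$. Also $v=A^{-1}(X-r_1)$ with $|r_1|\lesssim\epsilon_\star|v|$. Hence, with a constant independent of $\kappa$,
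\[
|v(t)|_x\lesssim|X^\rho(t)|_x+\mathbf 1_{t<\kappa}|v_0|_x+\int_{(t-\kappa)_+}^t\big(1+\epsilon_\star\rho(t-\tau)\big)\|v(\tau)\|_x\dd\tau .
\]
Once inserted in \eqref{concat}, the last term contributes at most
\[
C(\kappa+\epsilon_\star)\int_0^te^{-\gamma_1(t-\tau)}\|v(\tau)\|_x\dd\tau .
\]
We choose $\kappa$ and $\epsilon_\star\le\epsilon_T$ so that $C(\kappa+\epsilon_\star)\le\gamma_1-\gamma$. Gr\"onwall's lemma then gives \eqref{reduction}.

For $\Re\lambda=1$, the Laplace transform of $(X,s)$ is a bounded solution to \eqref{res} with
\[
\cF=v_0-e^{-\lambda t_\star}v(t_\star)+\lambda A^{-1}\widehat r_1+\Pi\big(\widehat r_2-GA^{-1}\widehat r_1\big).
\]
We apply Proposition~\ref{P.linear}, multiply by $\widehat\rho$ and invert the transform. Since $S$ vanishes for nonpositive times, $v(t_\star)$ does not contribute when $t\le t_\star$, and \eqref{Duhamel} follows.
\end{proof}

Note also that by \eqref{damping} and Gr\"onwall's lemma, a further application of Proposition~\ref{P.damping} satisfies
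\begin{equation}\label{crude}
\|v(t)\|_x\le C_0e^{C_0T}\|v(t_\star)\|_x,\qquad t_\star\le t\le t_\star+T,\quad x\geq0 .
\end{equation}

\subsection{The relaxation case}

\begin{proof}[Proof of Theorem~\ref{Th.relax}]
Fix $\gamma\in(0,\gamma_\infty)$ and take $\theta$ from Proposition~\ref{P.linear}. Apply Lemma~\ref{L.reduction} with some $\eta\le\theta/2$. With $q=7/4$, define
\[
\zeta(t_\star)=\sup_{t\le t_\star}\Big(\int_0^\infty\|v(t)\|_x\dd x+(1+t)^{\frac12}\sup_{x\geq0}\|v(t)\|_x\Big)+\Big(\int_0^{t_\star}\|v(t)\|_0^q\dd t\Big)^{\frac1q}.
\]
We claim that, with $C_1$ independent of $t_\star$,
\begin{equation}\label{claim}
\zeta(t_\star)\le\epsilon_\star\quad\Longrightarrow\quad\zeta(t_\star)\le C_1\big(\epsilon_0+\zeta(t_\star)^2\big).
\end{equation}

Write $\zeta=\zeta(t_\star)$ and $r=|r_1|+|r_2|$. By \eqref{quad} and $|s|\lesssim\|v\|_0$,
\[
\|r(t)\|_{L^1}\lesssim\zeta^2(1+t)^{-\frac12},\qquad\|r(t)\|_{L^\infty}\lesssim\zeta^2(1+t)^{-1}.
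\]
Thus $\|r(t)\|_{L^q}^q\lesssim\zeta^{2q}(1+t)^{-5/4}$, and $\|r\|_{L^q_{t,y}}\lesssim\zeta^2$. Since $|v(t,y)|\lesssim e^{\eta y}\|v(t)\|_0$ and $2\eta\le\theta$, the localized part $r_\flat(t)=\int_0^\infty e^{-\theta y}r(t,y)\dd y$ is $O(\|v(t)\|_0^2)$. As $q\le2$, this gives
\begin{equation}\label{flat}
r_\flat(t)\lesssim\zeta^2(1+t)^{-1},\qquad\int_0^{t_\star}r_\flat(t)\dd t\lesssim\zeta^2 .
\end{equation}

We now estimate \eqref{Duhamel} with Proposition~\ref{P.linear}(i). By \eqref{E}, each kernel $\cE(t,z)$ has bounded integrals in $y$, in $y'$ and in $t$, and is at most $(1+t)^{-1/2}$. Therefore
\[
\|X^\rho(t)\|_{L^1}\lesssim\epsilon_0+\int_0^t\Big((1+t-\tau)^{-\frac12}\|r(\tau)\|_{L^1}+r_\flat(\tau)\Big)\dd\tau\lesssim\epsilon_0+\zeta^2,
\]
and
\begin{align*}
\|X^\rho(t)\|_{L^\infty}&\lesssim\frac{\epsilon_0}{(1+t)^{\frac12}}+\int_0^{t/2}\frac{\|r(\tau)\|_{L^1}}{1+t-\tau}\dd\tau+\int_{t/2}^t\frac{\|r(\tau)\|_{L^\infty}}{(1+t-\tau)^{\frac12}}\dd\tau+\int_0^t\frac{r_\flat(\tau)}{(1+t-\tau)^{\frac12}}\dd\tau\\
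&\lesssim(\epsilon_0+\zeta^2)(1+t)^{-\frac12}.
\end{align*}
In the last integral we used the second bound in \eqref{flat} for $\tau<t/2$ and the first one for $\tau>t/2$.

It remains to estimate $|X^\rho|_0$ in $L^q(0,t_\star)$. The function $|S(t)v_0|_0$ is $O(\epsilon_0)$ in both $L^1_t$ and $L^\infty_t$, hence in $L^q_t$. All the expressions \eqref{z} satisfy $z\gtrsim|y-y'|$, so that $(1+z)^{-1/2}\lesssim(1+y)^{1/2}(1+y')^{-1/2}$. Consequently
\[
\int_0^\infty\!\!\int_0^\infty e^{-\eta y}\big(|\d_tS|+|S\,\Pi|\big)(t,y,y')\dd y\dd t\lesssim(1+y')^{-\frac12}.
\]
We use Minkowski's inequality in $y'$, Young's inequality in time and H\"older's inequality in $y'$. The function $(1+y')^{-1/2}$ belongs to $L^{7/3}$, and $7/3$ is the exponent conjugate to $q$. We obtain
\[
\big\|\,|X^\rho|_0\big\|_{L^q(0,t_\star)}\lesssim\epsilon_0+\int_0^\infty(1+y')^{-\frac12}\|r(\cdot,y')\|_{L^q_t}\dd y'\lesssim\epsilon_0+\|r\|_{L^q_{t,y}}\lesssim\epsilon_0+\zeta^2 .
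\]
Since $\int|X^\rho|_x\dd x\lesssim\|X^\rho\|_{L^1}$ and $\sup_x|X^\rho|_x\lesssim\|X^\rho\|_{L^\infty}$, inserting these three estimates in \eqref{reduction} proves \eqref{claim}.

We may assume that $\zeta(0)\le2C_1\epsilon_0$. Suppose that the solution is constructed up to $t_\star\in T\NN$, with $\zeta(t_\star)\le2C_1\epsilon_0$. If $\epsilon$ is small, Proposition~\ref{P.damping} extends it up to $t_\star+T$. By \eqref{crude}, $\zeta(t_\star+T)\le C_2\epsilon_0$, with $C_2$ independent of $t_\star$. If $C_2\epsilon\le\epsilon_\star$ and $C_2^2\epsilon\le1$, then \eqref{claim} improves this to $\zeta(t_\star+T)\le2C_1\epsilon_0$. Hence the solution is global and $\zeta\le2C_1\epsilon_0$ at all times.

Set $\psi(t)=\int_0^ts$ and $V(t)=U(t,\cdot+\psi(t))-\uU$. The norms of $V$ in $BV^1$ and $BV^\infty$ are equivalent to $\int\|v\|_x\dd x$ and $\sup_x\|v\|_x$. This gives the stated bounds for $p=1$ and $p=\infty$, and the other values of $p$ follow from H\"older's inequality. The bound on $\psi'$ follows from $|s|\lesssim\|v\|_0$. Finally, integrating the first $m$ components of \eqref{eq-v} and using \eqref{bc}, we find
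\[
\psi(t)\,(U_+-U_-)_\I=\int_\RR\big(V(t)-V_0\big)_\I\dd x .
\]
This bounds $\psi$ when $(U_+)_\I\neq(U_-)_\I$.
\end{proof}

\subsection{The case of a spectral gap}

\begin{proof}[Proof of Theorem~\ref{Th.gap}]
Let $\gamma<\gamma'<\gamma_0$. Recall that $\gamma_0\le\gamma_\infty$, and apply Lemma~\ref{L.reduction} and Proposition~\ref{P.linear}(ii) with rate $\gamma'$. Set
\[
\zeta(t_\star)=\sup_{t\le t_\star}\ \sup_{x\geq0}\ e^{\gamma t}\|v(t)\|_x .
\]
If $\zeta\le\epsilon_\star$, then $\|r_1(t)\|_{L^\infty}+\|r_2(t)\|_{L^\infty}\lesssim\zeta^2e^{-\gamma t}$. By \eqref{Duhamel}, $\|X^\rho(t)\|_{L^\infty}\lesssim(\epsilon_0+\zeta^2)e^{-\gamma t}$, and \eqref{reduction} gives \eqref{claim} for this new $\zeta$. The same induction as above yields a global solution with $\zeta\lesssim\epsilon_0$. Then $|s(t)|\lesssim\epsilon_0e^{-\gamma t}$, and we conclude with $\psi_\infty=\int_0^\infty s\dd t$.
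\end{proof}

\section{Further comments}\label{s:comments}

The theorems provide a global solution for each initial datum, obtained from a random choice scheme, and describe its behavior. We have not proved uniqueness within a class of entropy solutions. In Theorem~\ref{Th.relax} we also have not proved that the phase $\psi$ has a limit.

Genuine nonlinearity or linear degeneracy is used only in Section~\ref{s:damping}, through the classical solution of the Riemann problem and Glimm's interaction estimate. It is the one structural requirement that we add for the sake of rough data; it is not needed for the regular perturbations of \cite{FR}. Proposition~\ref{P.damping} does not use (H4), and it uses (H3) only through the signs of the numbers $\gamma_i$. It is therefore available for any non-characteristic front satisfying (H1), (H2) and $\gamma_\infty>0$, including fronts that are unstable at bounded frequencies.

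Two kinds of profiles are outside the present analysis. With several shocks, waves can be reflected back and forth between them, and a further condition on the products of reflection coefficients should enter the damping estimate. At a sonic point, the normalization $B_{ii}\equiv-\gamma_i$ is no longer possible in general. The scalar results of \cite{DR2} show that stability then depends on the regularity of the perturbations, so that a $BV$ theory would require a different spectral assumption.

\begin{thebibliography}{99}

\bibitem{AG} D.~Amadori and G.~Guerra. Global weak solutions for systems of balance laws. \emph{Appl. Math. Lett.} 12 (1999).

\bibitem{Ba} J.~B\"arlin. Nonlocalized damping estimates for hyperbolic systems of balance laws in one space dimension. arXiv:2604.27877.

\bibitem{Br} A.~Bressan. \emph{Hyperbolic systems of conservation laws. The one-dimensional Cauchy problem.} Oxford University Press, 2000.

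\bibitem{Ch} I-L.~Chern. Stability theorem and truncation error analysis for the Glimm scheme and for a front tracking method for flows with strong discontinuities. \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{Da1} C.~M.~Dafermos. BV solutions for hyperbolic systems of balance laws with relaxation. \emph{J. Differential Equations} 255 (2013).

\bibitem{Da2} C.~M.~Dafermos. Redistribution of damping in hyperbolic systems of conservation laws. \emph{Atti Accad. Peloritana Pericolanti} 91 (2013), suppl.~1, A7.

\bibitem{DH} C.~M.~Dafermos and L.~Hsiao. Hyperbolic systems of balance laws with inhomogeneity and dissipation. \emph{Indiana Univ. Math. J.} 31 (1982).

\bibitem{DR1} V.~Duch\^ene and L.~M.~Rodrigues. Large-time asymptotic stability of Riemann shocks of scalar balance laws. \emph{J. Funct. Anal.} 279 (2020). arXiv:1810.08481.

\bibitem{DR2} V.~Duch\^ene and L.~M.~Rodrigues. Stability and instability in scalar balance laws: fronts and periodic waves. \emph{Anal. PDE} 15 (2022). arXiv:2006.14236.

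\bibitem{FR} G.~Faye and L.~M.~Rodrigues. Exponential asymptotic stability of Riemann shocks of hyperbolic systems of balance laws. \emph{SIAM J. Math. Anal.} 55 (2023). arXiv:2207.12686.

\bibitem{Gl} J.~Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.} 18 (1965).

\bibitem{HZ} P.~Howard and K.~Zumbrun. Stability of undercompressive shock profiles. \emph{J. Differential Equations} 225 (2006).

\bibitem{Liu} T.-P.~Liu. Hyperbolic conservation laws with relaxation. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{MN} C.~Mascia and R.~Natalini. $L^1$ nonlinear stability of traveling waves for a hyperbolic system with relaxation. \emph{J. Differential Equations} 132 (1996).

\bibitem{MZ1} C.~Mascia and K.~Zumbrun. Pointwise Green's function bounds and stability of relaxation shocks. \emph{Indiana Univ. Math. J.} 51 (2002).

\bibitem{MZ2} C.~Mascia and K.~Zumbrun. Stability of large-amplitude shock profiles of general relaxation systems. \emph{SIAM J. Math. Anal.} 37 (2005).

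\bibitem{MeZ} G.~M\'etivier and K.~Zumbrun. Large viscous boundary layers for noncharacteristic nonlinear hyperbolic problems. \emph{Mem. Amer. Math. Soc.} 175 (2005), no.~826.

\bibitem{RZ} L.~M.~Rodrigues and K.~Zumbrun. Linear damping estimates for periodic roll wave solutions of the inviscid Saint-Venant equations and related systems of hyperbolic balance laws. arXiv:2504.12804.

\bibitem{Sm} J.~Smoller. \emph{Shock waves and reaction-diffusion equations.} Second edition, Springer, 1994.

\bibitem{SYZ} A.~Sukhtayev, Z.~Yang and K.~Zumbrun. Spectral stability of hydraulic shock profiles. \emph{Phys. D} 405 (2020). arXiv:1810.01490.

\bibitem{YZ} Z.~Yang and K.~Zumbrun. Stability of hydraulic shock profiles. \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem{Z} K.~Zumbrun. Pseudodifferential damping estimates and stability of relaxation shocks. arXiv:2407.14484.

\bibitem{ZH} K.~Zumbrun and P.~Howard. Pointwise semigroup methods and stability of viscous shock waves. \emph{Indiana Univ. Math. J.} 47 (1998).

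\end{thebibliography}

\end{document}
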